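\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\bS{\mathbb S}
\def\cO{\mathcal O}

\begin{document}

\title{On the rationality of real intersections of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a very general real complete intersection of three or more quadrics, one of which is an ellipsoid, is neither stably rational nor ruled if it has dimension at least $3$ and a real point. In large dimension these varieties are geometrically rational, and their real locus may be a sphere. The obstruction comes from the action of correspondences on equivariant cohomology, and it applies more generally to complete intersections of degree divisible by~$4$.
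\end{abstract}

\maketitle

\section*{Introduction}

Two varieties $X$ and $V$ over a field $k$ are \textit{stably birational} if $X\times\P^a_k$ and $V\times\P^b_k$ are birational over $k$ for some $a,b\geq 0$. One calls $X$ \textit{stably rational} if it is stably birational to a point, and \textit{ruled} if it is birational to a product $V\times\P^1_k$. When $k=\R$, the real locus of a smooth projective stably rational variety is nonempty and connected. It is a classical problem to decide, in a given class of geometrically rational varieties, whether this is the only obstruction. Among smooth complete intersections, the condition is sufficient, even for rationality, in the case of:
\begin{enumerate}[label=(\roman*)]
\item quadrics, by stereographic projection;
\item cubic surfaces and intersections of two quadrics in $\P^4_\R$, by Comessatti \cite{Com};
\item intersections of two quadrics in $\P^6_\R$, by Hassett--Koll\'ar--Tschinkel \cite{HKT}.
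\end{enumerate}
It does not imply the rationality of an intersection of two quadrics in $\P^5_\R$, as Hassett and Tschinkel showed \cite{HT1}. Their argument, like that of Benoist and Wittenberg for conic bundles \cite{BW2}, uses intermediate Jacobians. It is confined to dimension $3$ and does not obstruct stable rationality.

In higher dimension, the main tool is degeneration. Over $\C$, it proves the stable irrationality of very general intersections of three quadrics in $\P^7$ \cite{HPT}, and of very general hypersurfaces of degree $\geq 4$ in every dimension \cite{Hot,BBPZ}. For geometrically rational real varieties it is less conclusive, since an infinitesimal deformation parameter cannot be replaced by a real number. Colliot-Th\'el\`ene, Pirutka and Scavia \cite{CTPS} obtain in this way stably irrational intersections of two quadrics in $\P^5$ and $\P^9$, with semi-algebraically connected real locus, over the field of real Puiseux series only. Over $\R$ itself, the Brauer group detects some stably irrational quadric bundles with connected real locus \cite{CTP}, but it gives nothing for smooth complete intersections of dimension $\geq 3$.

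\vspace{1em}

We treat the problem over $\R$, in all dimensions, for intersections of $r\geq 3$ quadrics. A smooth such intersection of dimension $n$ is geometrically rational as soon as
\begin{equation}
\label{range}
n\geq \frac{r(r+1)}{2}-1
\end{equation}
(see Lemma \ref{lemrational}). For $r=3$, the rationality question over nonclosed fields was taken up in \cite{HT2}, where it is answered positively in large dimension over finite fields and function fields of complex curves. In the range (\ref{range}), we know of no earlier example over $\R$ with $r\geq 3$ that has connected real locus and is not rational.

The varieties that we consider have affine equations
\begin{equation}
\label{eqmain}
x_1^2+\dots+x_{n+r}^2=1,\qquad q_2(x)=\dots=q_r(x)=0,
\end{equation}
where $q_2,\dots,q_r\in\R[x_1,\dots,x_{n+r}]$ have degree $2$. Our main result settles their rationality problem for very general coefficients, whatever the topology of the real locus.

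\begin{thm}[Theorem \ref{thquadrics}]
\label{thAintro}
Let $r\geq 3$ and $n\geq 3$. Assume that the coefficients of $q_2,\dots,q_r$ are algebraically independent over $\Q$ and that (\ref{eqmain}) has a real solution. Then the real variety (\ref{eqmain}) is not stably birational to any variety of dimension $<n$. In particular, it is neither stably rational nor ruled.
\end{thm}

It follows that Comessatti's criterion fails for every $r\geq 3$ throughout the range (\ref{range}), even in its stable form and even for the simplest real locus.

\begin{cor}[Corollary \ref{corspheres}]
\label{corintro}
Let $r\geq 3$ and let $n$ satisfy (\ref{range}). Consider the $r$-tuples of real quadratic forms in $n+r+1$ variables that define a smooth complete intersection with real locus diffeomorphic to $\bS^n$. They form a nonempty open cone $\Omega$, and all these varieties are geometrically rational. However:
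\begin{enumerate}[label=(\roman*)]
\item every stable birational class over $\R$ has measure zero in $\Omega$;
\item the integral points of $\Omega$ that define a variety which is stably rational or ruled over $\R$ have density zero.
\end{enumerate}
\end{cor}

\vspace{.5em}

Both statements follow from a criterion that is not specific to quadrics. Let $X\subset\P^N_\R$ be a smooth complete intersection of dimension $n$, with primitive cohomology $P\subset H^n(X(\C),\Q)$. We call a loop in $X(\R)$ \textit{odd} if it is not contractible in $\P^N(\R)$. There is no odd loop if $X(\R)$ misses a hyperplane, or if it is simply connected. Our hypotheses are:
\begin{enumerate}[label=(\alph*)]
\item\label{hypa} $n\geq 3$ and the degree of $X$ is divisible by $4$;
\item\label{hypb} $X(\R)$ is nonempty and contains no odd loop;
\item\label{hypc} every $\gamma\in\CH^n(X\times X)$ acts on $P$ as multiplication by a scalar $m(\gamma)$.
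\end{enumerate}

\begin{thm}[Theorem \ref{thcriterion}]
\label{thBintro}
If $X$ satisfies \ref{hypa}, \ref{hypb} and \ref{hypc}, then it is not universally $\CH_0$-trivial and not stably birational to a variety of dimension $<n$. Moreover, every dominant rational map $V\times\P^1_\R\dashrightarrow X$ with $\dim V=n-1$ has even degree.
\end{thm}

Given \ref{hypa}, condition \ref{hypc} holds for very general equations and for most equations with rational coefficients, except for even-dimensional intersections of two quadrics (Proposition \ref{propgeneric}). For instance, a very general real quartic hypersurface whose real locus is a sphere is not ruled over $\R$, in any dimension $n\geq 3$. Its stable irrationality also follows from \cite{BBPZ}, whereas Koll\'ar's theorem on nonruled complex hypersurfaces \cite{Kol} requires a degree of about $2n/3$.

To prove Theorem \ref{thBintro}, we show that the integer $m(\gamma)$ is even whenever $\gamma$ is supported over a divisor of one of the two factors. Since the diagonal has $m=1$, it cannot be a sum of such correspondences. An argument of Voisin \cite[\S 3]{Voi1} reduces us to the case $\gamma=\Gamma^t\circ\Gamma$, where $\Gamma$ is a correspondence from $X$ to a smooth projective connected variety $W$ of dimension $n-2$. We have no control over $W$, and we use two different obstructions according to whether it has a real point. Both involve the class $\omega$ of $-1$ in mod $2$ equivariant cohomology.

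If $W(\R)\neq\varnothing$, no power of $\omega$ vanishes on $W$. On $X$, however, the hyperplane class $h$ is killed by $\omega^{n-1}$. This forces $\Gamma_*h=0$, and it also ties the action of $\gamma$ on $h$ to the parity of $m(\gamma)$. Congruences of this kind between the multiplicities of a correspondence are familiar from the work of Karpenko and Merkurjev on anisotropic quadrics \cite{KM}. If $W(\R)=\varnothing$ and $m(\gamma)$ is odd, we compute in two ways the rank of $1+\sigma$ on $H^n(X(\C),\Z/2)$, where $\sigma$ is complex conjugation, and we find that it is both odd and even.

Our method does not apply in odd degree, in particular to cubics. It also leaves open the case of special equations, for which \ref{hypc} may fail.

\section{Equivariant cohomology of real complete intersections}
\label{sec1}

This section contains the topological input, which is gathered in Proposition \ref{proptop}.

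\subsection{The real-complex exact sequence}

Write $G=\Gal(\C/\R)=\{1,\sigma\}$. Let $V$ be a smooth projective equidimensional variety over $\R$, not necessarily geometrically connected. We set
$$H^k(V):=H^k(V(\C),\Z/2)\quad\textrm{and}\quad H^k_G(V):=H^k_G(V(\C),\Z/2).$$
These finite groups are the mod $2$ \'etale cohomology groups of $V_\C$ and of $V$; see \cite[\S 1]{BW1} for the facts recalled here. Let $\omega\in H^1_G(V)$ be the pull-back of the generator of $H^1(G,\Z/2)$. Restriction and transfer fit in a long exact sequence
\begin{equation}
\label{rc}
\cdots\to H^{k-1}_G(V)\xrightarrow{\ \omega\ }H^k_G(V)\xrightarrow{\ \res\ }H^k(V)\xrightarrow{\ \tr\ }H^k_G(V)\xrightarrow{\ \omega\ }H^{k+1}_G(V)\to\cdots,
\end{equation}
and they satisfy $\res\circ\tr=1+\sigma$ and $\tr(x\,\res(a))=\tr(x)\,a$.

A correspondence $\Gamma\in\CH^c(V\times V')$ induces maps $\Gamma_*$ from the cohomology of $V$ to that of $V'$, equivariant or not, that shift degrees by $2(c-\dim V)$. They commute with $\sigma$ on $H^*$ and with all the arrows of (\ref{rc}). We write $x\cdot y:=\int_V xy$ for the intersection pairing on $V(\C)$. The transpose $\Gamma^t$ acts as the adjoint of $\Gamma$.

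If $V(\R)\neq\varnothing$, restricting to a real point shows that $\omega^k\neq 0$ for all $k\geq 0$. If $V(\R)=\varnothing$, then $H^*_G(V)$ is the cohomology of the closed manifold $V(\C)/G$, so it vanishes in degrees $>2\dim V$. In this case, evaluation on the fundamental class of $V(\C)/G$ is denoted by $\int_{V/G}$, and
\begin{equation}
\label{inttr}
\int_{V/G}\tr(x)=\int_V x\quad\textrm{for all }x\in H^{2\dim V}(V).
\end{equation}

When $V\subset\P^N_\R$, the letter $h$ stands for the hyperplane class in any of these cohomology theories.

\subsection{Varieties without real points}

The first lemma is classical (see \cite{Arn} and \cite[Chapter VII, \S 7]{Bre}).

\begin{lem}
\label{lemArnold}
Let $W$ be smooth projective of dimension $k$ over $\R$, with $W(\R)=\varnothing$. Then $y\cdot\sigma y=0$ for all $y\in H^k(W)$.
\end{lem}

\begin{proof}
Let $G$ act on $W(\C)\times W(\C)$ by exchanging the factors. Steenrod's external square is an equivariant class lifting $y\times y$. Pulling it back by the equivariant map $(\id,\sigma)$ shows that the cup product of $y$ and $\sigma y$ lies in the image of $\res$. Its transfer therefore vanishes, and we apply (\ref{inttr}).
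\end{proof}

The second one is an instance of the relations between $\omega$ and Chern classes studied by Benoist and Wittenberg \cite{BW3}. We give a direct proof.

\begin{lem}
\label{lemWu}
Let $Z\subset\P^N_\R$ be a smooth complete intersection of dimension $k\geq 0$ and of degree divisible by $4$, with $Z(\R)=\varnothing$. Then
$$\int_{Z/G}h^j\omega^{2k-2j}=0\quad\textrm{for }0\leq j\leq k.$$
\end{lem}

\begin{proof}
We use induction on $k$. If $k=0$, the set $Z(\C)/G$ has even cardinality $\deg(Z)/2$. Let $k\geq 1$. For $j\geq 1$, it suffices to apply the induction hypothesis to a smooth real hyperplane section of $Z$. It remains to treat $j=0$.

Set $M:=Z(\C)/G$. For $d\geq 0$, the line bundle $\cO_Z(d)$ descends to a real vector bundle of rank $2$ on $M$. Its orientation cover is $Z(\C)\to M$ and its mod $2$ Euler class is $dh$, so its total Stiefel--Whitney class is $1+\omega+dh$. If $Z$ has multidegree $(d_1,\dots,d_{N-k})$, the Euler and normal bundle sequences give
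$$w(M)=(1+\omega+h)^{N+1}(1+\omega)^{-1}\prod_{i=1}^{N-k}(1+\omega+d_ih)^{-1}.$$
Thus $w(M)\equiv(1+\omega)^k$ modulo $h$, in the subring generated by $\omega$ and $h$.

The total Wu class $v$ of $M$ satisfies $\int_M\Sq(a)=\int_M va$ for all $a$, and $\Sq(v)=w(M)$ by \cite[Theorem 11.14]{MS}. Hence
$$\int_M\Sq(a)\,w(M)^{-1}=\int_M\Sq(av^{-1})=\int_M a.$$
Take $a=\omega^{k-1}$. The right-hand side vanishes, as $k-1<2k$. On the left-hand side we may discard the monomials divisible by $h$, by the case $j\geq 1$. Since $\Sq(a)=\omega^{k-1}(1+\omega)^{k-1}$, we obtain
$$0=\int_M\omega^{k-1}(1+\omega)^{-1}=\int_M\omega^{2k}.$$
This completes the induction.
\end{proof}

\subsection{Complete intersections without odd loops}

Let $X\subset\P^N_\R$ be a smooth complete intersection of dimension $n$ satisfying \ref{hypa} and \ref{hypb}. By the Lefschetz hyperplane theorem and Poincar\'e duality, $H^*(X(\C),\Z)$ is torsion-free. For $0\leq k\leq 2n$ with $k\neq n$, the group $H^k(X)$ is zero if $k$ is odd and is $\Z/2$ if $k$ is even; it is generated by $h^{k/2}$ if moreover $k<n$. If $n$ is even, the class $h^{n/2}$ is indivisible in $H^n(X(\C),\Z)$. We define $\eta\in H^n(X)$ by
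$$\eta:=h^{n/2}\ \textrm{ if $n$ is even},\qquad \eta:=0\ \textrm{ if $n$ is odd}.$$

\begin{lem}
\label{lemY}
There is a smooth section $Y\subset X$ by a real hypersurface of odd degree such that $Y(\R)=\varnothing$.
\end{lem}

\begin{proof}
By \ref{hypb}, the inverse image of $X(\R)$ in the unit sphere $\bS^N$ is a trivial double cover. It thus carries a continuous odd function with values $\pm1$. Approximate this function within $1/2$ by a polynomial, take the odd part, and homogenize it with powers of $\sum x_i^2$. We get a form of odd degree with no zero on $X(\R)$. By Bertini's theorem, a small general perturbation of this form defines $Y$.
\end{proof}

The class of $Y$ in $H^2_G(X)$ is $h$, and Lemma \ref{lemWu} applies to $Y$. We let $T^k\subset H^k_G(X)$ be the span of the monomials $h^j\omega^{k-2j}$ with $1\leq j\leq k/2$.

\begin{prop}
\label{proptop}
The following assertions hold.
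\begin{enumerate}[label=(\roman*)]
\item The monomials $h^j\omega^{k-2j}$ with $0\leq j\leq k/2$ are linearly independent in $H^k_G(X)$ if $k\leq n$, and they form a basis if $k<n$.
\item The transfer $\tr:H^k(X)\to H^k_G(X)$ is zero if $k<n$ and injective if $n<k<2n$.
\item One has $T^k=0$ if $k>n$.
\item If $k<n$, then $T^k$ is the kernel of $\omega^{n+1-k}:H^k_G(X)\to H^{n+1}_G(X)$.
\item There is $z\in H^n(X)$ such that $(1+\sigma)z=\eta$ and $z\cdot\eta=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The Leray--Hirsch theorem gives $H^*_G(\P^N_\R)=\Z/2[\omega,h]/(h^{N+1})$. The cohomology of the pair $(\P^N(\C),X(\C))$ vanishes in degrees $\leq n$, hence so does its equivariant cohomology. This proves (i). In particular, $\res$ is onto in degrees $<n$, which gives the first half of (ii).

Now let $j<n$ and let $x\in H^{2j}(X)$ be such that $\tr(x)\in T^{2j}$. By (\ref{inttr}) and Lemma \ref{lemWu},
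\begin{equation}
\label{keyid}
x\cdot h^{n-j}=\int_Y x|_Y\,h^{n-j-1}=\int_{Y/G}\tr(x)|_Y\,h^{n-j-1}=0.
\end{equation}
When $2j>n$, this implies $x=0$ by Poincar\'e duality. Therefore
\begin{equation}
\label{keyimp}
\textrm{if $n<k<2n$, $x\in H^k(X)$ and $\tr(x)\in T^k$, then $x=0$.}
\end{equation}
The second half of (ii) follows.

We prove (iii) by descending induction on $k$. Multiplication by $h$ factors through $H^*_G(Y)$, so $T^k=0$ for $k>2n$. Assume that $n<k\leq 2n$ and $T^{k+1}=0$, and let $t\in T^k$. Then $\omega t=0$, so $t=\tr(x)$ for some $x\in H^k(X)$. If $k<2n$, then $x=0$ by (\ref{keyimp}). If $k=2n$, then $x$ is a multiple of the class of a real point. It lies in the image of $\res$, and again $t=0$.

For $k<n$, one has $H^k_G(X)=T^k\oplus(\Z/2)\,\omega^k$ by (i). So (iv) follows from (iii) and from $\omega^{n+1}\neq 0$.

In (v), take $z=0$ if $n$ is odd. If $n$ is even, the class $h^{n/2}\in T^n$ is killed by $\omega$, so it equals $\tr(z)$ for some $z\in H^n(X)$. Applying $\res$ gives $(1+\sigma)z=\eta$, and (\ref{keyid}) gives $z\cdot\eta=0$.
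\end{proof}

\section{A parity obstruction}
\label{sec2}

We turn to Theorem \ref{thBintro}. Throughout this section, $X\subset\P^N_\R$ is a smooth complete intersection of dimension $n$ satisfying \ref{hypa}, \ref{hypb} and \ref{hypc}.

\subsection{The criterion}

By definition, $X$ is \textit{universally $\CH_0$-trivial} if $\deg:\CH_0(X_F)\to\Z$ is bijective for every field $F\supset\R$. Here is a more complete form of Theorem \ref{thBintro}.

\begin{thm}
\label{thcriterion}
\begin{enumerate}[label=(\roman*)]
\item The variety $X$ is not universally $\CH_0$-trivial, and it is not stably birational to a variety of dimension $<n$.
\item Every dominant rational map $V\times\P^1_\R\dashrightarrow X$ with $\dim V=n-1$ has even degree.
\item If a smooth projective variety $V$ over $\R$ is stably birational to $X$, then the Hodge structure $P$ embeds in $H^n(V(\C),\Q)$.
\end{enumerate}
\end{thm}

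\begin{rem}
(i) None of the three hypotheses can be omitted. An ellipsoid satisfies \ref{hypb} and \ref{hypc} and is rational. An intersection of two quadrics in $\P^6_\R$ with real locus $\bS^4$ satisfies \ref{hypa} and \ref{hypb}, and is rational by \cite{HKT}. For \ref{hypb}, see Remark \ref{remodd}.

(ii) Assertion (iii) is a real counterpart, in all dimensions, of results of Voisin on complex Fano threefolds \cite{Voi2}.
\end{rem}

Since $X$ is neither a linear space nor a quadric, $P\neq 0$. The scalar $m(\gamma)$ is thus well defined and additive in $\gamma$. It is an integer because $\gamma_*$ preserves $H^n(X(\C),\Z)$. As the intersection pairing is nondegenerate on $P$, one has
\begin{equation}
\label{mt}
m(\gamma^t)=m(\gamma).
\end{equation}

\begin{lem}
\label{lemlink}
Let $\gamma\in\CH^n(X\times X)$ and set $m:=m(\gamma)$.
\begin{enumerate}[label=(\roman*)]
\item There is $c\in\Z/2$ such that $\gamma_*x=mx+c\,(x\cdot\eta)\,\eta$ for all $x\in H^n(X)$. In particular, $\gamma_*-m$ is nilpotent on $H^n(X)$.
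\item For $k<n$, the map $\gamma_*$ preserves $T^k$, and $\gamma_*-m$ is nilpotent on $T^k$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) is clear if $n$ is odd. Let $n$ be even. The linear form $x\mapsto x\cdot h^{n/2}$ maps $H^n(X(\C),\Z)$ onto $\Z$, and $\gamma_*-m$ vanishes on its kernel. So there is an integral class $y$ with $(\gamma_*-m)x=(x\cdot h^{n/2})\,y$ for all $x$. For $p\in P$, it follows from (\ref{mt}) that
$$(x\cdot h^{n/2})(y\cdot p)=x\cdot(\gamma^t_*-m)p=0.$$
Hence $y$ is orthogonal to $P$, and is an integral multiple of the indivisible class $h^{n/2}$. This gives the formula. Nilpotence follows because $\eta\cdot\eta=\deg(X)=0$ in $\Z/2$.

Let $k<n$. Since $\gamma_*$ commutes with $\omega$, it preserves $T^k$ by Proposition \ref{proptop}~(iv). By Proposition \ref{proptop} (i) and (iii), multiplication by $\omega^{n-k}$ embeds $T^k$ in the kernel of $\omega$ on $H^n_G(X)$, which is $\tr(H^n(X))$. Assertion (ii) now follows from (i).
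\end{proof}

\subsection{Varieties of dimension $n-2$}

The heart of the argument is the following statement.

\begin{prop}
\label{propW}
Let $W$ be a smooth projective connected variety of dimension $n-2$ over $\R$, and let $\Gamma\in\CH^{n-1}(X\times W)$. Then $m(\Gamma^t\circ\Gamma)$ is even.
\end{prop}

\begin{proof}
Set $\gamma:=\Gamma^t\circ\Gamma$ and suppose that $m(\gamma)$ is odd. Note that $\Gamma_*$ lowers degrees by $2$.

\smallskip
\textit{Step 1: the variety $W$ has no real point.}
Lemma \ref{lemlink} (ii) applies to $T^2=\{0,h\}$, because $n\geq 3$. It shows that $\gamma_*h=h\neq 0$. Hence $\Gamma_*h$ is the nonzero element $1$ of $H^0_G(W)=\Z/2$. By Proposition \ref{proptop} (iii),
$$\omega^{n-1}=\Gamma_*(h\,\omega^{n-1})=0\quad\textrm{in }H^{n-1}_G(W).$$
Therefore $W(\R)=\varnothing$.

\smallskip
\textit{Step 2: the rank $\rho$ of $1+\sigma$ on $H^n(X)$ is odd.}
Let $A\subset H^*_G(X)$ and $B\subset H^*(X)$ be the generalized eigenspaces of $\gamma_*$ for the eigenvalue $1$, taken in each degree. Since $\gamma_*$ factors through $H^*_G(W)$, Step 1 shows that $A$ is finite-dimensional.

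We claim that
$$B=\bigoplus_{0<k<2n}H^k(X).$$
Indeed, $\gamma_*$ vanishes on $H^0(X)$ and on $H^{2n}(X)$, because $H^{-2}(W)=H^{2n-2}(W)=0$. It is unipotent on $H^n(X)$ by Lemma \ref{lemlink} (i). It is unipotent on $H^k(X)=\res(T^k)$ for $0<k<n$, by Lemma \ref{lemlink} (ii). As $\gamma=\gamma^t$, duality gives the same conclusion for $n<k<2n$.

Passing to a generalized eigenspace preserves exactness. So (\ref{rc}) gives an exact sequence
$$A\xrightarrow{\ \omega\ }A\xrightarrow{\ \res\ }B\xrightarrow{\ \tr\ }A\xrightarrow{\ \omega\ }A.$$
The kernel and the cokernel of $\omega$ on $A$ have equal dimensions, whence $\dim B=2\dim\tr(B)$. Put $b:=\dim H^n(X)$ and $s:=\lfloor\frac{n-1}{2}\rfloor$. Then $\dim B=b+2s$, and $\dim\tr(B)=\dim\tr(H^n(X))+s$ by Proposition \ref{proptop} (ii). We conclude that $\tr(H^n(X))$ has dimension $b/2$.

By (\ref{rc}), the kernel of $\res$ on $\tr(H^n(X))$ consists of the classes $\omega a$ with $a\in H^{n-1}_G(X)$ and $\omega^2a=0$. By Proposition \ref{proptop} (iv) and (i), it equals $\omega T^{n-1}$ and has dimension $s$. Since $1+\sigma=\res\circ\tr$, we get $\rho=b/2-s$.

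Finally, the Euler characteristic $\chi=2+2s+(-1)^nb$ of $X(\C)$ is divisible by $\deg(X)$, because $c_n(X)$ is an integral multiple of $h^n$. By \ref{hypa}, the integer $\chi/2$ is even. Since $\chi/2\equiv 1+\rho\pmod 2$, the rank $\rho$ is odd.

\smallskip
\textit{Step 3: the rank $\rho$ is even.}
Consider the symmetric bilinear form
$$\langle x,y\rangle:=x\cdot(1+\sigma)y$$
on $H^n(X)$. It has rank $\rho$. By Step 1, Lemma \ref{lemArnold} and Lemma \ref{lemlink} (i),
$$0=\Gamma_*x\cdot\sigma\Gamma_*x=\gamma_*x\cdot\sigma x=x\cdot\sigma x+c\,(x\cdot\eta)\quad\textrm{for all }x\in H^n(X).$$
In addition, $x\cdot x=x\cdot v_n$, where $v_n$ is the $n$-th Wu class of $X(\C)$. This class is a polynomial in the Chern classes of $X$, so it is a multiple of $\eta$. There is thus $\epsilon\in\Z/2$ such that, with $z$ as in Proposition \ref{proptop} (v),
$$\langle x,x\rangle=\epsilon\,(x\cdot\eta)=\langle x,\epsilon z\rangle\quad\textrm{for all }x\in H^n(X).$$

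Modulo its radical, a symmetric bilinear form over $\Z/2$ is either alternating or has an orthonormal basis. In the first case $\rho$ is even. In the second case, the last identity shows that the image of $\epsilon z$ is the sum of the basis vectors. Then $\rho$ is congruent modulo $2$ to $\langle\epsilon z,\epsilon z\rangle=\epsilon\,(z\cdot\eta)=0$.

\smallskip
Steps 2 and 3 contradict each other, so $m(\gamma)$ is even.
\end{proof}

\subsection{Correspondences supported over a divisor}

The reduction to Proposition \ref{propW} follows the method of \cite[\S 3]{Voi1}.

\begin{prop}
\label{propdeg}
Let $D\subsetneq X$ be a closed subset. If $\gamma\in\CH^n(X\times X)$ is supported on $D\times X$ or on $X\times D$, then $m(\gamma)$ is even.
\end{prop}

\begin{proof}
By (\ref{mt}), we may assume that $\gamma$ is supported on $X\times D$. By Hironaka's theorem, there is a birational morphism $\mu:X'\to X$ over $\R$, with $X'$ smooth projective, such that $\mu^{-1}(D)$ is a union of smooth divisors $\iota_j:D_j\hookrightarrow X'$. The class $(\id\times\mu)^*\gamma$ vanishes outside $X\times\mu^{-1}(D)$. It can thus be written as $\sum_j\phi_j$, where $\phi_j=(\id\times\iota_j)_*\psi_j$ and $\psi_j\in\CH^{n-1}(X\times D_j)$. For $x,y\in P$, we compute
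$$m(\gamma)^2\,(x\cdot y)=\mu^*\gamma_*x\cdot\mu^*\gamma_*y=\sum_{j,l}\phi_{j*}x\cdot\phi_{l*}y=\sum_{j,l}m(\phi_l^t\circ\phi_j)\,(x\cdot y).$$
The terms indexed by $(j,l)$ and $(l,j)$ are equal, by (\ref{mt}). Hence
$$m(\gamma)\equiv\sum_j m(\phi_j^t\circ\phi_j)\pmod 2.$$

Fix $j$. By Bertini's theorem, the first Chern class of the normal bundle of $D_j$ in $X'$ can be written as $\sum_i n_i[W_i]$, where $n_i\in\Z$ and the $W_i\subset D_j$ are smooth connected divisors defined over $\R$. Let $\Gamma_i\in\CH^{n-1}(X\times W_i)$ be the restriction of $\psi_j$. The self-intersection formula gives
$$\phi_{j*}x\cdot\phi_{j*}y=\iota_j^*\iota_{j*}\psi_{j*}x\cdot\psi_{j*}y=\sum_i n_i\,(\Gamma_{i*}x\cdot\Gamma_{i*}y).$$
So $m(\phi_j^t\circ\phi_j)=\sum_i n_i\,m(\Gamma_i^t\circ\Gamma_i)$, which is even by Proposition \ref{propW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcriterion}]
Set $F:=\R(X)$, and let $\delta\in\CH_0(X_F)$ be the restriction of the diagonal $\Delta_X$ to the generic fiber of the first projection. Suppose given a smooth projective connected variety $V$ over $\R$, a correspondence $\beta\in\CH^n(V\times X)$ and an integer $e$ such that
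\begin{equation}
\label{edelta}
e\,\delta\in\beta_*\CH_0(V_F).
\end{equation}
Extend a preimage of $e\,\delta$ to a class $\alpha\in\CH_n(X\times V)$. Then $e\,\Delta_X-\beta\circ\alpha$ restricts to zero in $\CH_0(X_F)$. By the localization sequence, it is supported on $D\times X$ for some closed subset $D\subsetneq X$. Proposition \ref{propdeg} yields
\begin{equation}
\label{econg}
e\equiv m(\beta\circ\alpha)\pmod 2.
\end{equation}
Assume moreover that $\dim V<n$. The cycle $\beta$ has dimension $\dim V$, so it does not dominate $X$. Then $\beta\circ\alpha$ is supported on $X\times D'$ for some closed subset $D'\subsetneq X$, and a second application of Proposition \ref{propdeg} shows that $e$ is even.

It remains to produce such data. If $X$ is universally $\CH_0$-trivial, then (\ref{edelta}) holds with $e=1$ and $V$ a real point of $X$.

In the other cases we may assume that $V$ is smooth projective, and we resolve the given rational map over $\R$. A birational morphism of smooth projective varieties induces an isomorphism on $\CH_0$ over $F$ \cite[Proposition 6.3]{CTC}, and so does a projection $V\times\P^a_\R\to V$. These isomorphisms and their inverses are given by correspondences defined over $\R$. Hence (\ref{edelta}) holds with $e=1$ if $V$ is stably birational to $X$. This proves (i). If $V\times\P^1_\R\dashrightarrow X$ has degree $e$ and is resolved by a morphism $f$, then (\ref{edelta}) holds because $f_*f^*\delta=e\,\delta$. This proves (ii).

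In the situation of (iii), the integer $m(\beta\circ\alpha)=m(\alpha^t\circ\beta^t)$ is odd by (\ref{econg}). The morphism of Hodge structures $\beta^t_*:P\to H^n(V(\C),\Q)$ is therefore injective.
\end{proof}

\section{Very general complete intersections}
\label{sec3}

We now verify hypothesis \ref{hypc}, and deduce Theorem \ref{thAintro} and Corollary \ref{corintro}.

\subsection{Monodromy}

Fix $n\geq 3$ and integers $d_1,\dots,d_r\geq 2$ whose product is divisible by $4$. If $n$ is even, assume that $(d_1,\dots,d_r)\neq(2,2)$. Set $N:=n+r$. The tuples of forms of degrees $d_1,\dots,d_r$ that define a smooth complete intersection in $\P^N$ form an open subset $U$ of an affine space over $\Q$. We write $X_u$ for the variety attached to $u$, and $P_u$ for its primitive cohomology.

We use the following theorem of Deligne \cite[\S 4.4]{Del} and Beauville \cite{Bea}. For complete intersections other than quadrics, cubic surfaces and even-dimensional intersections of two quadrics, the monodromy group of the universal family is infinite. Its Zariski closure is the symplectic or orthogonal group of $P_u$, and its subgroups of finite index act absolutely irreducibly on $P_u$.

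The next proposition is a standard consequence; the argument over $\Q$ is due to Serre and Terasoma \cite{Ser,Ter}.

\begin{prop}
\label{propgeneric}
The real variety $X_u$ satisfies \ref{hypc} if the coordinates of $u\in U(\R)$ are algebraically independent over $\Q$. It also satisfies \ref{hypc} for all $u\in U(\Q)$ outside a thin subset.
\end{prop}

\begin{proof}
Let $k\subset\R$ be the field generated by the coordinates of $u$. Let $\Pi$ be the image of the \'etale fundamental group of $U$ in $\GL(H^n(X_u(\C),\Q_2))$. It is a compact $2$-adic Lie group. In the first case, $u$ lies over the generic point of the normal scheme $U$, so $\Gal(\overline{k}/k)$ surjects onto $\Pi$. The same is true for $u\in U(\Q)$ outside a thin subset, by Hilbert's irreducibility theorem for $\ell$-adic Lie extensions \cite[\S 10.6]{Ser}.

A correspondence $\gamma$ is defined over a finitely generated extension of $k$, whose absolute Galois group has open image in $\Gal(\overline{k}/k)$. So $\gamma_*$ commutes with an open subgroup of $\Pi$, hence with a subgroup of finite index of the monodromy group. Under this subgroup, $H^n(X_u(\C),\Q)$ is the direct sum of a trivial representation and of $P_u$, which is nontrivial and absolutely irreducible. Schur's lemma gives \ref{hypc}.
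\end{proof}

\subsection{Intersections of quadrics}

From now on, $r\geq 3$ and $d_1=\dots=d_r=2$.

\begin{thm}
\label{thquadrics}
Let $n\geq 3$. Assume that the coefficients of $q_2,\dots,q_r$ are algebraically independent over $\Q$ and that (\ref{eqmain}) has a real solution. Then the homogenized equations define a smooth complete intersection $X\subset\P^N_\R$ for which all the conclusions of Theorem \ref{thcriterion} hold.
\end{thm}

\begin{proof}
Let $Q_1:=x_1^2+\dots+x_N^2-x_0^2$, and let $Q_2,\dots,Q_r$ be the homogenizations of $q_2,\dots,q_r$. All nondegenerate quadratic forms are equivalent over $\C$. Hence
$$(g,F_2,\dots,F_r)\mapsto(Q_1\circ g,\,F_2\circ g,\dots,F_r\circ g),$$
where $g\in\GL_{N+1}$ and the $F_i$ are quadratic forms, is a dominant morphism of varieties over $\Q$. Choose $g\in\GL_{N+1}(\R)$ whose entries are algebraically independent over the field generated by the coefficients of the $Q_i$. The image $u$ of $(g,Q_2,\dots,Q_r)$ then has algebraically independent coordinates. So $u\in U(\R)$, and $X\simeq X_u$ satisfies \ref{hypc} by Proposition \ref{propgeneric}.

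Hypothesis \ref{hypa} holds because $\deg(X)=2^r$. Hypothesis \ref{hypb} holds because $X(\R)$ is nonempty and misses the hyperplane $\{x_0=0\}$. Theorem \ref{thcriterion} therefore applies.
\end{proof}

For completeness, we recall the classical rationality construction over $\C$.

\begin{lem}
\label{lemrational}
If (\ref{range}) holds, then $X_u$ is rational over $\C$ for all $u\in U(\C)$.
\end{lem}

\begin{proof}
Let $I$ be the variety of pairs $(u,\Lambda)$, where $u$ is a tuple of quadratic forms and $\Lambda\subset\P^N$ is an $(r-1)$-plane on which they vanish. It is a vector bundle over a Grassmannian. The inequality (\ref{range}) implies that both $r(n+1)-r\binom{r+1}{2}$ and $n-2(r-1)$ are nonnegative. By \cite[Th\'eor\`eme 2.1]{DM}, the projection $(u,\Lambda)\mapsto u$ is then dominant.

In coordinates $(t_1,\dots,t_r,y_0,\dots,y_n)$ such that $\Lambda=\{y=0\}$, the equations read
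$$\sum_{j=1}^r\ell_{ij}(y)\,t_j+g_i(y)=0\quad\textrm{for }1\leq i\leq r,$$
with $\ell_{ij}$ linear and $g_i$ quadratic. On a dense open subset of $I$, one has $u\in U$ and $\det(\ell_{ij})\neq 0$, so that the projection $X_u\dashrightarrow\P^n$ from $\Lambda$ is birational. Thus $X_u$ is rational for general $u$. Since rationality specializes in smooth projective families \cite{KT}, it is rational for all $u\in U(\C)$.
\end{proof}

\begin{rem}
\label{remodd}
The projection $(u,\Lambda)\mapsto u$ is a submersion at a general real point of $I$. So the same construction gives a nonempty open subset of $U(\R)$ over which $X_u$ is rational over $\R$. Its very general points satisfy \ref{hypa} and \ref{hypc}, but a real line of $\Lambda$ is an odd loop.
\end{rem}

\begin{cor}
\label{corspheres}
Assume (\ref{range}), and let $\Omega\subset U(\R)$ be the set of $u$ such that $X_u(\R)$ is diffeomorphic to $\bS^n$. Then $\Omega$ is a nonempty open cone, $X_u$ is geometrically rational for all $u\in\Omega$, and:
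\begin{enumerate}[label=(\roman*)]
\item every stable birational class over $\R$ has measure zero in $\Omega$;
\item the integral points $u\in\Omega$ such that $X_u$ is stably rational or ruled over $\R$ have density zero.
\end{enumerate}
\end{cor}

\begin{proof}
The set $\Omega$ is a cone, and it is open by Ehresmann's theorem. The equations
$$x_1^2+\dots+x_N^2=x_0^2,\qquad x_0x_2=\dots=x_0x_r=0$$
cut out a sphere $\bS^n$ transversally in $\P^N(\R)$. So do their small perturbations, and a general one lies in $U(\R)$. Hence $\Omega\neq\varnothing$. Geometric rationality is Lemma \ref{lemrational}. For $u\in\Omega$, the variety $X_u$ satisfies \ref{hypa}, and it satisfies \ref{hypb} because $\bS^n$ is simply connected.

Assertion (ii) follows from Theorem \ref{thcriterion} and Proposition \ref{propgeneric}, since the integral points of a thin set have density zero \cite[\S 13.1]{Ser}.

To prove (i), fix a smooth projective variety $V$ over $\R$. Discarding a set of measure zero, we consider only those $u\in\Omega$ whose coordinates are algebraically independent. If $X_u$ is stably birational to $V$, Theorem \ref{thcriterion} (iii) shows that $P_u$ is isomorphic to one of the countably many Hodge substructures of $H^n(V(\C),\Q)$. Locally on $U(\C)$, this confines $u$ to countably many fibers of the period map. The period map is not constant, as the monodromy group would otherwise preserve a polarized integral Hodge structure and be finite. Its fibers are thus nowhere dense complex analytic subsets, and they meet $U(\R)$ in sets of measure zero.
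\end{proof}

\begin{thebibliography}{BBPZ}

\bibitem[Arn]{Arn} V. I. Arnold, \textit{Distribution of ovals of the real plane algebraic curves, involutions of four-dimensional smooth manifolds, and the arithmetic of integer-valued quadratic forms}, Funct. Anal. Appl. \textbf{5} (1971), 169--176.

\bibitem[Bea]{Bea} A. Beauville, \textit{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. \textbf{1194}, Springer, 1986, 8--18.

\bibitem[BW1]{BW1} O. Benoist and O. Wittenberg, \textit{On the integral Hodge conjecture for real varieties, I}, Invent. Math. \textbf{222} (2020), 1--77.

\bibitem[BW2]{BW2} O. Benoist and O. Wittenberg, \textit{The Clemens--Griffiths method over non-closed fields}, Algebr. Geom. \textbf{7} (2020), 696--721.

\bibitem[BW3]{BW3} O. Benoist and O. Wittenberg, \textit{The Wu relations in real algebraic geometry}, arXiv:2405.11603.

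\bibitem[BBPZ]{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka and Z. Zhang, \textit{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[Bre]{Bre} G. E. Bredon, \textit{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[CTC]{CTC} J.-L. Colliot-Th\'el\`ene and D. Coray, \textit{L'\'equivalence rationnelle sur les points ferm\'es des surfaces rationnelles fibr\'ees en coniques}, Compositio Math. \textbf{39} (1979), 301--332.

\bibitem[CTP]{CTP} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \textit{Certaines fibrations en surfaces quadriques r\'eelles}, arXiv:2406.00463.

\bibitem[CTPS]{CTPS} J.-L. Colliot-Th\'el\`ene, A. Pirutka and F. Scavia, \textit{Vari\'et\'es r\'eelles semi-alg\'ebriquement connexes non stablement rationnelles}, arXiv:2505.21477.

\bibitem[Com]{Com} A. Comessatti, \textit{Fondamenti per la geometria sopra le superficie razionali dal punto di vista reale}, Math. Ann. \textbf{73} (1912), 1--72.

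\bibitem[DM]{DM} O. Debarre and L. Manivel, \textit{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete}, Math. Ann. \textbf{312} (1998), 549--574.

\bibitem[Del]{Del} P. Deligne, \textit{La conjecture de Weil, II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[HKT]{HKT} B. Hassett, J. Koll\'ar and Yu. Tschinkel, \textit{Rationality of even-dimensional intersections of two real quadrics}, arXiv:2101.08931.

\bibitem[HPT]{HPT} B. Hassett, A. Pirutka and Yu. Tschinkel, \textit{Intersections of three quadrics in $\P^7$}, Surv. Differ. Geom. \textbf{22}, International Press, 2018, 259--274.

\bibitem[HT1]{HT1} B. Hassett and Yu. Tschinkel, \textit{Rationality of complete intersections of two quadrics over nonclosed fields}, with an appendix by J.-L. Colliot-Th\'el\`ene, Enseign. Math. \textbf{67} (2021), 1--44.

\bibitem[HT2]{HT2} B. Hassett and Yu. Tschinkel, \textit{Varieties of planes on intersections of three quadrics}, arXiv:1904.06313.

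\bibitem[Hot]{Hot} J. Hotchkiss, \textit{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[KM]{KM} N. Karpenko and A. Merkurjev, \textit{Essential dimension of quadrics}, Invent. Math. \textbf{153} (2003), 361--372.

\bibitem[Kol]{Kol} J. Koll\'ar, \textit{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[KT]{KT} M. Kontsevich and Yu. Tschinkel, \textit{Specialization of birational types}, Invent. Math. \textbf{217} (2019), 415--432.

\bibitem[MS]{MS} J. Milnor and J. Stasheff, \textit{Characteristic classes}, Ann. of Math. Stud. \textbf{76}, Princeton University Press, 1974.

\bibitem[Ser]{Ser} J.-P. Serre, \textit{Lectures on the Mordell--Weil theorem}, Aspects of Mathematics, Vieweg, 1989.

\bibitem[Ter]{Ter} T. Terasoma, \textit{Complete intersections with middle Picard number $1$ defined over $\Q$}, Math. Z. \textbf{189} (1985), 289--296.

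\bibitem[Voi1]{Voi1} C. Voisin, \textit{On the universal $\CH_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. \textbf{19} (2017), 1619--1653.

\bibitem[Voi2]{Voi2} C. Voisin, \textit{On the stable birational type of Fano threefolds}, arXiv:2611.14417.

\end{thebibliography}

\end{document}
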